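\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Hilbert cubes in dense sets and in colour classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dimension $d$ of the Hilbert cubes $a_0+\{0,a_1\}+\cdots+\{0,a_d\}$ that must occur in a dense subset of $\{1,\dots,N\}$, or in one class of a colouring of this interval.
\begin{itemize}
\item[a)] There are sets of density $1-o(1)$ in which every cube satisfies $d<\exp(6\sqrt{\log\log N})$. Hence the dimension guaranteed by positive density is $(\log N)^{o(1)}$. The previous bound $O(\sqrt{\log N})$, for distinct $a_i$, is due to Conlon, Fox and Sudakov and is best possible for random sets.
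\item[b)] There are colourings with three colours in which every monochromatic cube satisfies $d<\exp(2(\log\log N)^{2/3})$. Hence, for three or more colours, the numbers in Hilbert's cube lemma grow faster than $\exp(d^C)$ for every $C$. The previous lower bound was of the form $\exp(cd^2)$.
\item[c)] Corresponding bounds hold for infinite sets of density one, for sequences with bounded gaps, and for monochromatic Boolean algebras.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results on dense sets, discussion of methods}

Given positive integers $a_0,a_1,\dots,a_d$, the set
\[
H(a_0;a_1,\dots,a_d)=\Big\{a_0+\sum_{i=1}^d\omega_ia_i:\ \omega_i\in\{0,1\}\Big\}
\]
is called a Hilbert cube of dimension $d$. Some authors ask that the generators $a_1,\dots,a_d$ be distinct. We allow repetitions. As our theorems assert the absence of cubes, they hold under either convention. We write $[N]=\{1,\dots,N\}$.

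Hilbert \cite{Hilbert} proved in 1892 that every finite colouring of $\N$ has monochromatic cubes of every dimension. The density version is Szemer\'edi's cube lemma \cite{Sz}. For fixed $0<\delta<1$, let $F_\delta(N)$ be the largest $d$ such that every $A\subset[N]$ with $|A|\ge\delta N$ contains a cube of dimension $d$. The cube lemma gives
\[
F_\delta(N)\gg_\delta\log\log N.
\]
Hegyv\'ari \cite{Heg} studied how far this is from the truth. He showed that there are dense sets in which all cubes with distinct generators have dimension $O(\sqrt{\log N\log\log N})$, and Conlon, Fox and Sudakov \cite{CFS} reduced this to $O(\sqrt{\log N})$. Their bound is sharp for random sets, which contain arithmetic progressions of length $\gg\log N$, and therefore cubes with $\gg\sqrt{\log N}$ distinct generators.

These results leave open whether positive density forces cubes whose dimension is a fixed power of $\log N$. We show that it does not, even if the density tends to one.

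\begin{theorem}[Hilbert cubes in dense sets]\label{thm:dense}
For sufficiently large $N$ there is a set $A\subset[N]$ with
\[
|A|\ge\Big(1-\exp\big(-\tfrac1{20}\sqrt{\log\log N}\big)\Big)N
\]
such that every Hilbert cube contained in $A$ has dimension
\[
d<\exp\big(6\sqrt{\log\log N}\big).
\]
In particular, $F_\delta(N)=(\log N)^{o(1)}$ for every fixed $0<\delta<1$.
\end{theorem}

\begin{corollary}[Hilbert cubes in a set of density one]\label{cor:infinite}
There is a set $A\subset\N$ of asymptotic density one such that, for all $N\ge3$, every Hilbert cube in $A\cap[N]$ has dimension $O(\exp(6\sqrt{\log\log N}))$.
\end{corollary}

Random sets are inefficient here because a cube of large dimension may have few elements. By the following lemma of Dietmann and Elsholtz \cite{DE}, which builds on an argument of Schoen \cite{Schoen}, every such cube contains a long progression. A sharper form has been given by Korsky \cite{Korsky}.

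\begin{lemma}[Growth of progression-free cubes]\label{lem:growth}
Let $k\ge3$. A Hilbert cube of dimension $d$ which contains no arithmetic progression of length $k$ has at least $e^{d/k}$ elements.
\end{lemma}

Accordingly, we first remove all progressions of length $k$, and then destroy the remaining cubes at random. Gunderson and R\"odl \cite{GR} proceeded in this way with $k=3$, for sparse sets and cubes of fixed dimension.

For dense sets the first step is the difficult one. Fox and Hunter \cite{FH} and OpenAI \cite{OAI} recently obtained superexponential lower bounds for van der Waerden numbers. For a fixed number of colours, however, their intervals have length at most $k^{O(k)}$, whereas we need $k=(\log N)^{o(1)}$. We use Rankin's iteration \cite{Rankin} of Behrend's sums of squares \cite{Behrend}. In that construction each digit is confined to a short interval in order to prevent carries, at the cost of a constant factor in the density. Proposition \ref{prop:gate} below shows that on long progressions it suffices to exclude a very small proportion of the values of each digit, even for polynomial sequences of growing degree.

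Two ingredients of Proposition \ref{prop:gate} have been used before for linear sequences. Fox and Hunter \cite{FH} control progressions which wrap around a cyclic group by means of a highly divisible dilation. In \cite{OAI} such a dilation is combined with a random labelling of small boxes, a count of label sequences by hyperplane arrangements, and a single sum of squares.

\begin{remark}
We do not determine the order of magnitude of $F_\delta(N)$. Let $K_\delta(N)$ be the length of the longest progression guaranteed by density $\delta$. The last step of the proof of Theorem \ref{thm:dense} shows that
\[
K_\delta(N)-1\le F_\delta(N)\ll K_{\delta'}(N)\log\log N
\]
for fixed $\delta<\delta'<1$ and large $N$. So, apart from a factor $\log\log N$, the remaining gap is that in Szemer\'edi's theorem for fixed density.
\end{remark}

\subsection{Colourings, bounded gaps and Boolean algebras}

Let $h(d,r)$ be the least $N$ such that every colouring of $[N]$ with $r$ colours has a monochromatic cube of dimension $d$. This function was studied by Brown, Erd\H os, Chung and Graham \cite{BECG}. Gunderson and R\"odl \cite{GR} gave the upper bound $(2r)^{2^{d-1}}$, and a lower bound $r^{(1-o(1))(2^d-1)/d}$ for fixed $d$ and $r\to\infty$. For a fixed number of colours, Conlon, Fox and Sudakov \cite{CFS} obtained the lower bound $r^{cd^2}$ for cubes with distinct generators, and we know of no later improvement. We prove that $\log h(d,3)$ grows faster than every power of $d$.

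\begin{theorem}[Hilbert cubes in colour classes]\label{thm:colour}
For sufficiently large $N$ there is a colouring of $[N]$ with three colours in which every monochromatic Hilbert cube has dimension less than $\exp(2(\log\log N)^{2/3})$. Consequently, for all sufficiently large $d$ and all $r\ge3$,
\[
h(d,r)>\exp\big(d^{\frac13\sqrt{\log d}}\big).
\]
\end{theorem}

Here no integers may be discarded, so carries cannot be avoided and a different construction is required. We collect the digits into a polynomial and replace the sum of squares by squaring in $\R[t]$. The result is a partition of $[N]$ of Rankin's type on which progressions display very few patterns (Proposition \ref{prop:partition}). To each class we assign a list of two permitted colours; such lists also occur in \cite{FH}. The choice within the lists is needed to destroy the large cubes. For this reason our proof does not cover $r=2$, which we leave open.

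\begin{corollary}[Hilbert cubes in sequences with bounded gaps]\label{cor:gaps}
For sufficiently large $N$ there are positive integers $b_1<\dots<b_N$ with $b_{n+1}-b_n\le7$ such that every Hilbert cube in $\{b_1,\dots,b_N\}$ has dimension less than $\exp(2(\log\log N)^{2/3})+2$.
\end{corollary}

A Boolean algebra of dimension $d$ is a family $\{X_0\cup\bigcup_{i\in J}X_i:J\subset[d]\}$, where $X_0,\dots,X_d$ are pairwise disjoint sets and $X_1,\dots,X_d$ are non-empty. For the corresponding Ramsey problem, and its connection with Hilbert cubes, see \cite{GRS} and \cite{AW}.

\begin{corollary}[Monochromatic Boolean algebras]\label{cor:boolean}
Let $d$ be sufficiently large and $n<\exp(d^{\frac13\sqrt{\log d}})$. Then the subsets of $[n]$ can be coloured with three colours so that no Boolean algebra of dimension $d$ is monochromatic.
\end{corollary}

\section{Hilbert cubes in dense sets, proof of Theorem \ref{thm:dense}}

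\subsection{Preparations}

We write $\fr x=x-\fl x$, and $\|x\|$ for the distance from $x$ to the nearest integer. Throughout, $I=\{0,1,\dots,k-1\}$, and a progression of length $k$ is a sequence of integers $n_i=a+ih$ $(i\in I)$ with $h\ge1$. We include the short proof of Lemma \ref{lem:growth}.

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Let $H_j=H(a_0;a_1,\dots,a_j)$, and split $H_j$ into maximal progressions of difference $a_{j+1}$. There are at least $|H_j|/(k-1)$ of them, and each is followed by its own element of $H_{j+1}\setminus H_j$. Thus $|H_{j+1}|\ge\frac k{k-1}|H_j|\ge e^{1/k}|H_j|$.
\end{proof}

\begin{lemma}\label{lem:union}
Let $N$ be sufficiently large, $3\le k\le(\log N)^{1/3}$ and $(\log N)^{-1/3}\le\eta\le1/2$. Put $d=\lceil2k\log\log N\rceil$. Then
\[
\sum_H(1-\eta)^{|H|}\le\frac1N,
\]
where $H$ runs over the Hilbert cubes of dimension $d$ in $[N]$ which contain no progression of length $k$.
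\end{lemma}

\begin{proof}
There are at most $N^{d+1}$ terms. By Lemma \ref{lem:growth} we have $|H|\ge(\log N)^2$, so each term is at most $N^{-\eta\log N}$. Finally, $\eta\log N\ge(\log N)^{2/3}\ge d+2$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $B\ge1$, and let $\Lambda_1,\dots,\Lambda_u$ be real linear forms in $R$ variables with $|\Lambda_\nu|\le B$ on $[0,1]^R$. Then $(\fl{\Lambda_1},\dots,\fl{\Lambda_u})$ takes at most $(4uB)^R$ values on $[0,1]^R$.
\end{lemma}

\begin{proof}
The value is determined by which of the inequalities $\Lambda_\nu\ge z$ hold, where $z\in\Z$ and $|z|\le B$. There are $n\le3uB$ such inequalities. Choose one point for each value that occurs. After lowering every threshold $z$ by a sufficiently small amount, these points lie in different open regions of an arrangement of at most $n$ hyperplanes in $\R^R$. It is well known that there are at most $\sum_{j\le R}\binom nj\le(n+1)^R$ such regions.
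\end{proof}

\begin{lemma}\label{lem:interpolation}
Let $1\le m\le w<k$, and let $\Omega\subset\{0,\dots,w\}$ have $m+1$ elements. There is a positive integer $\Delta\le k^{m^2}$ dividing $w!$ such that the following holds for every real polynomial $f$ of degree at most $m$.
\begin{itemize}
\item[(i)] If $f$ takes integer values on $\Omega$, then $\Delta f$ has integer coefficients.
\item[(ii)] If $|f(i)|\le\sigma$ for $i\in\Omega$, then all coefficients of $f$, and all values of $f$ on $I$, are at most $k^{m+1}\sigma$ in absolute value.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lagrange's formula
\[
f(X)=\sum_{a\in\Omega}\frac{f(a)}{\pi_a}\prod_{b\in\Omega\setminus\{a\}}(X-b),\qquad\pi_a=\prod_{b\in\Omega\setminus\{a\}}(a-b).
\]
Each $\pi_a$ divides $a!(w-a)!$, and hence $w!$. It also divides the product of the differences of all pairs from $\Omega$, which is at most $k^{m^2}$. So (i) holds with $\Delta$ the least common multiple of the $\pi_a$. The coefficients of $\prod_{b\ne a}(X-b)$, and its values on $I$, are bounded by $k^m$. As $m+1\le k$, this gives (ii).
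\end{proof}

\subsection{Polynomial sequences modulo one}

\begin{proposition}\label{prop:gate}
Let $m\ge2$ and $k\ge3$ be integers, let $0<\varepsilon<1$, and suppose that
\begin{equation}\label{eq:klarge}
k\ge400m^6\varepsilon^{-2}(\log k)^2.
\end{equation}
Then there are a positive integer $\lambda$ without prime factors exceeding $k/2$, and a finite union of intervals $G\subset[0,1)$ of measure at most $6\varepsilon$, with the following property. If $P$ is a real polynomial of degree at most $m$ and $\fr{P(i)}\notin G$ for all $i\in I$, then
\begin{equation}\label{eq:flat}
\big|\fr{\lambda P(i)}-\fr{\lambda P(0)}\big|\le k^{-m}\qquad(i\in I).
\end{equation}
\end{proposition}

\begin{proof}
For an integer $T\ge k^{6m^2}$, divide $[0,1)$ into the cells $[z/T,(z+1)/T)$, and put $M(T)=\lceil5m\varepsilon^{-1}\log T\rceil$. The sequence of cells visited by $\fr{P(i)}$, $i\in I$, depends only on the coefficients of $P$ modulo one. By Lemma \ref{lem:count}, with $u=k$, $R=m+1$ and $B=Tk^{m+1}$, there are at most $(4Tk^{m+2})^{m+1}\le T^{4m}$ such sequences.

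Select each cell independently with probability $\varepsilon$. A sequence with at least $M(T)$ different cells avoids the selected ones with probability at most $T^{-5m}$. The selected cells have total measure greater than $2\varepsilon$ with probability at most $1/2$. Hence there is a union of cells $G_T$, of measure at most $2\varepsilon$, such that every sequence avoiding $G_T$ visits fewer than $M(T)$ cells. If $mM(T)<k$, such a sequence lies in the same cell for $m+1$ of the indices $0,1,\dots,mM(T)$.

We use this at two scales. The first will bound a denominator, and the second will supply the accuracy needed to clear it. Put
\[
T_1=k^{6m^2},\qquad w=mM(T_1),\qquad\lambda=w!,\qquad T_2=\lambda T_1.
\]
Then $6m^2\le w\le31m^4\varepsilon^{-1}\log k<k/2$. So $T_2\le k^{2w}$, and by \eqref{eq:klarge}
\[
mM(T_2)\le11m^2\varepsilon^{-1}w\log k\le341m^6\varepsilon^{-2}(\log k)^2<k.
\]
The set
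\[
G=G_{T_1}\cup G_{T_2}\cup\{x\in[0,1):\|\lambda x\|\le\varepsilon\}
\]
has measure at most $6\varepsilon$.

Suppose that $\fr{P(i)}\notin G$ for all $i\in I$. There are sets $\Omega_1\subset\{0,\dots,w\}$ and $\Omega_2\subset I$ of size $m+1$ such that $\fr{P(i)}$ lies in a single cell $[c_\nu,c_\nu+1/T_\nu)$ for $i\in\Omega_\nu$. Let $Z_\nu$ be the polynomial of degree at most $m$ which agrees with $\fl{P(i)}$ on $\Omega_\nu$, and write
\[
P=c_\nu+Z_\nu+E_\nu\qquad(\nu=1,2).
\]
By Lemma \ref{lem:interpolation} we have $|E_\nu(i)|\le k^{m+1}/T_\nu$ on $I$. Moreover $\Delta_\nu Z_\nu\in\Z[X]$, where $\Delta_\nu\le k^{m^2}$ and $\Delta_1\mid\lambda$. For $i\in I$ the number
\[
(Z_1(i)-Z_1(0))-(Z_2(i)-Z_2(0))=(E_2(i)-E_2(0))-(E_1(i)-E_1(0))
\]
is an integer multiple of $1/(\Delta_1\Delta_2)$ of absolute value at most $4k^{m+1}/T_1<k^{-2m^2}$. It therefore vanishes, and
\[
\lambda P(i)-\lambda P(0)=\lambda(Z_1(i)-Z_1(0))+\lambda(E_2(i)-E_2(0)).
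\]
The first term on the right is an integer. The second has absolute value at most $2k^{m+1}/T_1\le k^{-m}$. Since $k^{-m}<\varepsilon<\|\lambda P(0)\|$, we obtain \eqref{eq:flat}.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $\ell=\sqrt{\log\log N}$, and put
\begin{gather*}
s=\fl{2\ell/3},\qquad m=2^s,\qquad D=3\lceil e^{3\ell/2}\rceil,\qquad k=\lceil e^{5.9\ell}\rceil,\\
\eta=\tfrac14e^{-\ell/20},\qquad\varepsilon=\frac{\eta}{6(s+1)D}.
\end{gather*}
The logarithm of the right hand side of \eqref{eq:klarge} is $(4\log2+3.1+o(1))\ell$, and $4\log2+3.1<5.88$. So for large $N$ Proposition \ref{prop:gate} provides $\lambda$ and $G$.

For $0\le j\le s$ let
\[
Q_j=(k/2)^{(D/3)^{s-j}}.
\]
Then $Q_j^3=Q_{j+1}^D$ for $j<s$, and $Q_0^D\ge N$ because $(D/3)^{s+1}\ge e^{\ell^2}=\log N$. As $D\le k^{1/3}$ and $Q_j\ge k/2$, the prime number theorem allows us to choose a set $\mathcal P_j$ of $D$ primes in $(Q_j,2Q_j]$. These sets are disjoint, and none of their elements divides $\lambda$.

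We define functions $q_j:[N]\to\Z\cap[0,Q_j^D]$ for $0\le j\le s$, starting from $q_0(n)=n$. Suppose that $q_j$ is given, and let $p\in\mathcal P_j$. By averaging, there is a real number $\tau_p$ such that the function
\[
\xi_p(n)=q_j(n)/p+\tau_p
\]
satisfies $\fr{\xi_p(n)}\in G$ for at most $6\varepsilon N$ values $n\in[N]$. Put $y_p(n)=\fl{p\fr{\lambda\xi_p(n)}}$. Then $0\le y_p(n)<p$ and
\begin{equation}\label{eq:digit}
y_p(n)=p\fr{\lambda\xi_p(n)}-\fr{p\lambda\tau_p}=\lambda q_j(n)+\fl{p\lambda\tau_p}-p\fl{\lambda\xi_p(n)}.
\end{equation}
If $j<s$, we continue with
\[
q_{j+1}(n)=\sum_{p\in\mathcal P_j}y_p(n)^2\le4DQ_j^2\le Q_{j+1}^D.
\]
Let $S$ be the set of $n\in[N]$ with $\fr{\xi_p(n)}\notin G$ for all $p\in\mathcal P_0\cup\dots\cup\mathcal P_s$. Then $|S|\ge(1-\eta)N$.

Suppose that $S$ contains a progression $(n_i)_{i\in I}$. We show by induction that, for $0\le j\le s$, the sequence $q_j(n_i)$ is a non-constant polynomial in $i$ of degree at most $2^j$. This is clear for $j=0$. Assume it for some $j\le s$, and let $p\in\mathcal P_j$. Then \eqref{eq:flat} applies to $P(i)=\xi_p(n_i)$. The differences of order $2^j+1$ of $\lambda P(i)$ vanish, so those of $\fl{\lambda P(i)}$ are integers of absolute value at most $2^{m+1}k^{-m}<1$, and vanish as well. By \eqref{eq:digit}, $y_p(n_i)$ is a polynomial in $i$ of degree at most $2^j$.

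At least one of the polynomials $y_p(n_i)$, $p\in\mathcal P_j$, is non-constant. Otherwise, by \eqref{eq:digit} and $p\nmid\lambda$, the sequence $q_j(n_i)$ would be constant modulo $\prod_{p\in\mathcal P_j}p>Q_j^D$, and hence constant. If $j<s$, it follows that $q_{j+1}(n_i)$ is a non-constant polynomial of degree at most $2^{j+1}$, since leading terms cannot cancel in a sum of real squares. This completes the induction. For $j=s$, however, every $p\in\mathcal P_s$ is at most $k$. By \eqref{eq:flat} and \eqref{eq:digit} we then have $|y_p(n_i)-y_p(n_0)|\le k^{1-m}<1$, so all these polynomials are constant. This contradiction shows that $S$ contains no progression of length $k$.

Finally, delete each element of $S$ independently with probability $\eta$, and let $A$ be the remaining set. The probability that more than $3\eta N$ elements are deleted is at most $1/3$. By Lemma \ref{lem:union}, the probability that $A$ contains a cube of dimension $\lceil2k\ell^2\rceil$ is at most $1/N$. So there is a set $A$ with $|A|\ge(1-4\eta)N$ which contains no cube of this or any larger dimension. Since $\lceil2k\ell^2\rceil\le e^{6\ell}$ for large $N$, the theorem follows.
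\end{proof}

\section{Proof of Theorem \ref{thm:colour}}

\subsection{Preparations}

For a real polynomial $f$ in any number of variables, $\fl f$ and $\fr f$ are formed coefficient by coefficient. We write $|f|$ for the largest absolute value of a coefficient, and $|f|_1$ for the sum of these absolute values. The next lemma brings the square of a very small polynomial up to a prescribed size, while the degree grows only by a constant factor.

\begin{lemma}\label{lem:multiplier}
Let $g\ge3$ and $V\ge2g+2$ be integers, and let $\kappa>0$. There is $\beta\in\R[t]$ of degree at most $20g$ with the following property. If $y\in\R[t]$ has degree at most $g$ and $V^{-g}\le|y|\le1$, then some coefficient of $\beta y^2$ lies in $[\kappa/V,\kappa]$.
\end{lemma}

\begin{proof}
Let $v$ run over $V-g,\dots,V$, so that $\sqrt V\le v\le V$, and define
\[
\beta=\kappa V^{-3g}\sum_{a=0}^{20g}\Big(\sum_vv^a\Big)t^{20g-a}.
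\]
For $0\le b\le18g$ the coefficient of $t^{20g-b}$ in $\beta y^2$ is $\kappa V^{-3g}S_b$, where
\[
S_b=\sum_vv^by(v)^2.
\]
We have $S_0\le(g+1)^3V^{2g}\le V^{3g}$. By Lagrange's formula,
\[
|y|\le(g+1)(V+1)^g\max_v|y(v)|\le V^{2g}\max_v|y(v)|,
\]
whence $S_0\ge V^{-6g}$. All terms of $S_b$ are non-negative, so $\sqrt V\le S_{b+1}/S_b\le V$. In particular $S_{18g}\ge V^{3g}$. The largest $b\le18g$ with $S_b\le V^{3g}$ therefore satisfies $S_b\ge V^{3g-1}$.
\end{proof}

\subsection{A partition with few patterns}

\begin{proposition}\label{prop:partition}
Let $s,D\ge2$ be integers, and put
\[
m=2^s,\qquad g_j=2D\cdot22^j,\qquad R=(g_s+1)(m+1)^{s+1}.
\]
Suppose that $k\ge2R$ and $\log N\le D^{s+1}$. Then there is a map $c$ from $[N]$ to a finite set with the following properties.
\begin{itemize}
\item[(i)] On every progression of length $k$ in $[N]$, each value of $c$ occurs at most $m$ times.
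\item[(ii)] As $(n_i)_{i\in I}$ runs over these progressions, there are at most $k^{12(s+1)m^2R}$ different sequences $(c(n_i))_{i\in I}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $U=2k^{m^2}$ and $U_j=U^{D^{s-j}}$ for $0\le j\le s$, and let
\[
\theta=\frac1U\sum_{b=0}^{g_0}U_0^{-b}t^b.
\]
For $0\le j<s$, let $\beta_j$ be given by Lemma \ref{lem:multiplier} with $g=g_j$, $V=U_{j+1}$ and $\kappa=1/U$. Define
\[
x_0(n)=\fr{n\theta},\qquad x_{j+1}(n)=\fr{\beta_jx_j(n)^2},\qquad c(n)=\big(\fl{U^4x_j(n)}\big)_{0\le j\le s}.
\]
Thus $x_j(n)\in\R[t]$ has degree at most $g_j$. In what follows, $n_i=a+ih$ $(i\in I)$ is a progression in $[N]$.

\smallskip
\emph{Proof of} (i). Suppose that $c(n_i)$ is constant on a set $\Omega\subset I$ of size $m+1$. Let $P_j(X)$ be the polynomial of degree at most $m$, with coefficients in $\R[t]$, such that $P_j(i)=x_j(n_i)$ for $i\in\Omega$. We apply Lemma \ref{lem:interpolation} to each power of $t$ separately; the resulting $\Delta$ satisfies $1/\Delta\ge2/U$. On $\Omega$, each coefficient of $x_j(n_i)$ is within $U^{-4}$ of a constant. Hence, if $y$ is the coefficient of a positive power of $X$ in $P_j$, then
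\begin{equation}\label{eq:small}
|y|\le k^{m+1}U^{-4}<U^{-2}.
\end{equation}
We claim that $P_j$ has degree $2^j$ in $X$, and that its leading coefficient $y_j\in\R[t]$ satisfies $|y_j|\ge U_j^{-2}$. As $U_s=U$, the case $j=s$ contradicts \eqref{eq:small}.

We prove the claim by induction. Put $W_0=(a+hX)\theta$, and $W_j=\beta_{j-1}P_{j-1}^2$ for $j\ge1$. Then $W_j$ has degree at most $2^j$ in $X$, and we first check that for some $b$
\begin{equation}\label{eq:window}
\text{the coefficient of }t^bX^{2^j}\text{ in }W_j\text{ lies in }[U_j^{-2},U^{-1}].
\end{equation}
Let $j=0$. The coefficients of $h\theta$ form a geometric progression with ratio $1/U_0$. The first is at least $1/U$, and the last is at most $1/U$, because $h\le N\le U_0^{g_0}$. So one of them lies in $[1/(UU_0),1/U]$. Now let $j\ge1$. By the induction hypothesis and \eqref{eq:small},
\[
1\ge|y_{j-1}|\ge U_{j-1}^{-2}=U_j^{-2D}\ge U_j^{-g_{j-1}}.
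\]
By Lemma \ref{lem:multiplier}, some coefficient of $\beta_{j-1}y_{j-1}^2$ lies in $[1/(UU_j),1/U]$. Since $U\le U_j$, this proves \eqref{eq:window} in both cases.

The polynomial $W_j-P_j$ has degree at most $m$ in $X$ and takes values in $\Z[t]$ on $\Omega$. So all its real coefficients lie in $\Delta^{-1}\Z$. Together with \eqref{eq:small}, this shows that $P_j$ has no terms of degree greater than $2^j$ in $X$. Moreover, the number in \eqref{eq:window} has distance at least $U_j^{-2}$ from $\Delta^{-1}\Z$. Therefore $|y_j|\ge U_j^{-2}$, as claimed.

\smallskip
\emph{Proof of} (ii). We introduce variables $Y_0,\dots,Y_{s-1}$, which will stand for the carries, and attach to the progression the polynomials
\[
F_0=\fr{(a+hX)\theta},\qquad F_{j+1}=\fr{\beta_j(F_j-Y_j)^2}.
\]
Their coefficients lie in $[0,1)$. By induction, $F_j$ involves only those monomials $t^bX^eY_0^{e_0}\cdots Y_{j-1}^{e_{j-1}}$ for which
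\begin{equation}\label{eq:weights}
e+\sum_{l<j}2^le_l\le2^j\qquad\text{and}\qquad b+\sum_{l<j}g_le_l\le g_j.
\end{equation}
There are at most $R$ such monomials.

For $i\in I$ we define $f_j(i)\in\R[t]$ and $z_j(i)\in\Z[t]$ recursively: $f_j(i)$ is obtained from $F_j$ by substituting $X=i$ and $Y_l=z_l(i)$ for $l<j$, and $z_j(i)=\fl{f_j(i)}$. By \eqref{eq:weights} both have degree at most $g_j$. Since the substituted polynomials have integer coefficients,
\[
f_0(i)\equiv n_i\theta,\qquad f_{j+1}(i)\equiv\beta_j\big(f_j(i)-z_j(i)\big)^2\pmod{\Z[t]}.
\]
It follows by induction that $\fr{f_j(i)}=x_j(n_i)$.

All coefficients of $f_j(i)$ and $z_j(i)$ are non-negative, and
\begin{equation}\label{eq:size}
|z_j(i)|_1\le|f_j(i)|_1\le k^{(j+2)2^j}\le U.
\end{equation}
Indeed, if this holds for all smaller indices, then by \eqref{eq:weights} each monomial becomes, after substitution, a polynomial whose coefficients have sum at most $k^{(j+1)2^j}$. There are at most $R\le k$ monomials, and $(s+2)2^s\le m^2$. Note that this argument applies to any choice of the coefficients of $F_j$ in $[0,1]$.

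Now fix $z_l(i)$ for all $l<j$ and $i\in I$. Then the coefficients of the polynomials $U^4f_j(i)$, $i\in I$, are at most $k^2$ fixed linear forms in the coefficients of $F_j$, and by \eqref{eq:size} these forms are bounded by $U^5$ on the unit cube. By Lemma \ref{lem:count}, there are at most $(4k^2U^5)^R\le U^{6R}$ possibilities for
\[
\big(\fl{U^4f_j(i)}\big)_{i\in I}.
\]
On dividing by $U^4$ with remainder we recover from this both $z_j(i)$ and $\fl{U^4x_j(n_i)}$. Taking $j=0,\dots,s$ in turn, we find at most $U^{6(s+1)R}$ sequences $(c(n_i))_{i\in I}$. As $U\le k^{2m^2}$, this proves (ii).
\end{proof}

\subsection{The colouring}

\begin{proof}[Proof of Theorem \ref{thm:colour}]
Let $L=\log\log N$, and take
\[
s=\fl{L^{1/3}},\qquad D=\lceil\exp(L^{2/3})\rceil,\qquad k=\lceil\exp(1.8L^{2/3})\rceil.
\]
Then $D^{s+1}\ge\log N$. In the notation of Proposition \ref{prop:partition} we have $\log m=O(L^{1/3})$ and $\log R=(1+\log2+o(1))L^{2/3}$, where $1+\log2<1.7$. So the proposition applies for large $N$. The number of sequences in (ii) is $\exp(o(k/m))$, and by (i) each of them contains at least $k/m$ different values.

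Let $\psi$ assign to the values of $c$ independent, uniformly distributed elements of $\{0,1,2\}$. The image of a given sequence misses one of $0,1,2$ with probability at most $3(2/3)^{k/m}$. We can therefore fix $\psi$ so that $\psi(c(n))$ takes all three values on every progression of length $k$ in $[N]$.

Now choose the colours $\chi(n)$, $n\in[N]$, independently, with $\chi(n)$ uniformly distributed in
\[
\{0,1,2\}\setminus\{\psi(c(n))\}.
\]
On a progression of length $k$ each colour is forbidden somewhere. Hence a cube containing such a progression is never monochromatic. Any other cube $H$ is monochromatic with probability at most $3\cdot2^{-|H|}$. By Lemma \ref{lem:union} with $\eta=1/2$, the probability that some cube of dimension $\lceil2kL\rceil$ is monochromatic is at most $3/N$. Since $\lceil2kL\rceil\le\exp(2L^{2/3})$ for large $N$, the first assertion follows.

For the second, let $d$ be large and
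\begin{equation}\label{eq:N}
N=\big\lceil\exp\big(d^{\frac13\sqrt{\log d}}\big)\big\rceil.
\end{equation}
Then $2L^{2/3}=(2\cdot3^{-2/3}+o(1))\log d<\log d$. So $\chi$ has no monochromatic cube of dimension $d$, and $h(d,r)\ge h(d,3)>N$.
\end{proof}

\section{Proofs of Corollaries \ref{cor:infinite}, \ref{cor:gaps} and \ref{cor:boolean}}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
For all large $j$ let $A_j\subset[2^j]$ be given by Theorem \ref{thm:dense}. The union $A$ of the sets $2^j+A_j$ has density one. Let $H(a_0;a_1,\dots,a_d)\subset A\cap[N]$ have largest element $M$, where $a_1\le\dots\le a_d$. Put
\[
u=\fl{d/4},\qquad b=M-(a_1+\dots+a_{2u}),\qquad b'=b+a_1+\dots+a_u.
\]
Since $b>M/2$, the interval $[b,M]$ meets at most two of the blocks $(2^j,2^{j+1}]$. Therefore one of the subcubes
\[
H(b;a_1,\dots,a_u)\subset[b,b'],\qquad H(b';a_{u+1},\dots,a_{2u})\subset[b',M]
\]
lies in a single set $2^j+A_j$, where $2^j<N$. Thus $u<\exp(6\sqrt{\log\log N})$.
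\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Let $\chi:[N]\to\{0,1,2\}$ be the colouring from Theorem \ref{thm:colour}, and put $b_n=5n+\chi(n)$. The gaps lie between $3$ and $7$. Given a cube of dimension $d$ in this sequence, write
\[
a_0+\sum_{i=1}^d\omega_ia_i=5n(\omega)+\rho(\omega),\qquad\rho(\omega)=\chi(n(\omega)),
\]
for $\omega\in\{0,1\}^d$. The mixed second differences of $\rho$ are multiples of $5$ of absolute value at most $4$, so they vanish. Hence $\rho(\omega)$ and $n(\omega)$ are affine functions with integer coefficients. As $\rho$ takes values in $\{0,1,2\}$, it depends on at most two of the $\omega_i$. Every other $\omega_i$ has the positive coefficient $a_i/5$ in $n(\omega)$. This gives a monochromatic cube of dimension at least $d-2$, and the bound follows from Theorem \ref{thm:colour}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boolean}]
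Let $N$ be as in \eqref{eq:N}, so that $n+1\le N$, and let $\chi$ be the corresponding colouring. As in \cite{AW} we colour by cardinality, giving $X\subset[n]$ the colour $\chi(|X|+1)$. A monochromatic Boolean algebra of dimension $d$ would yield the monochromatic cube $H(|X_0|+1;|X_1|,\dots,|X_d|)$, and no such cube exists.
\end{proof}

\end{document}
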